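\documentclass[12pt]{amsart}
\usepackage{amssymb,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}
\newcommand{\acc}{\operatorname{acc}}
\newcommand{\otp}{\operatorname{otp}}
\newcommand{\cf}{\operatorname{cf}}

\begin{document}

\title[Sch\"affer's diameter problem]{Sch\"affer's diameter problem has a negative answer in the absence of large cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sch\"affer asked whether the isomorphism class of every infinite dimensional Banach space has infinite Banach--Mazur diameter. Johnson and Odell proved that this is so for separable spaces. We show that the general answer is negative unless there is an inner model with a measurable cardinal. If there is no such model, then every Banach space is $1$-complemented in a space any two of whose renormings are at distance at most $81$. The examples have density $\lambda^+$, where $\lambda$ is a strong limit cardinal of countable cofinality. Every equivalent norm on them becomes standard once a subspace of density $\lambda$ has been split off, and every space of density $\lambda$ is absorbed by what remains.
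\end{abstract}

\maketitle

\section{Introduction}

The {\em diameter of the isomorphism class} of a Banach space $X$ is
$$D(X)=\sup\{d(X_1,X_2): X_1\text{ and }X_2\text{ are isomorphic to }X\},$$
where $d$ is the Banach--Mazur distance. Thus $D(X)$ is finite when all equivalent renormings of $X$ are uniformly isomorphic. In 1976 Sch\"affer \cite[p.~99]{Sc} asked whether $D(X)=\infty$ for every infinite dimensional $X$. Our main result is the following.

\begin{theorem}\label{main}
Suppose that there is no inner model with a measurable cardinal. Then every Banach space is isometric to a $1$-complemented subspace of a Banach space $X$ with $D(X)\le 81$.
\end{theorem}

The hypothesis holds in G\"odel's universe $L$, so a negative answer to Sch\"affer's question is consistent with ZFC. The theorem says considerably more than this. Its hypothesis also holds in every set-generic extension of $L$, so that no set forcing over $L$ can remove all counterexamples. Moreover, a positive answer implies the consistency of a measurable cardinal, and so cannot be shown consistent from the consistency of ZFC alone. We do not know whether a counterexample can be constructed with no hypothesis at all.

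The earlier results known to us point in the positive direction. Gurarii observed that $D(X)=\infty$ for infinite dimensional superreflexive spaces and for the classical spaces (see \cite{JO}). The separable case was settled in \cite{JO}.

\begin{theorem}[Johnson--Odell]\label{JOthm}
If $X$ is separable and infinite dimensional, then $D(X)=\infty$.
\end{theorem}

Their proof rests on the observation that a space with $D(X)<K$ is {\em $K$-elastic}, meaning that whatever embeds into it does so with constant $K$. Alspach and Sar\i\ \cite{AS} later proved that separable infinite dimensional elastic spaces contain $C[0,1]$. With the distortion of $C[0,1]$ from \cite{LP}, this gives a structural explanation of Theorem~\ref{JOthm}. Both arguments use ordinal indices and need separability. For nonseparable spaces, Godefroy \cite{Go} proved that $D(X)=\infty$ if $X$ is a subspace of $\ell_\infty$ with an uncountable $\omega$-independent set. He deduced that under Martin's Maximum the same is true of all infinite dimensional subspaces of $\ell_\infty$.

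Our examples are built at the successor of a singular cardinal. The precise result, a theorem of ZFC, uses Jensen's principle $\square_\lambda$, which is recalled in Section~2.

\begin{theorem}\label{square}
Let $\lambda$ be an uncountable strong limit cardinal of countable cofinality. Assume $2^\lambda=\lambda^+$ and $\square_\lambda$. Then there is a Banach space $X$ of density $\lambda^+$ such that
\begin{enumerate}[label=(\roman*)]
\item $D(X)\le 81$;
\item every Banach space of density at most $\lambda$ is isometric to a $1$-complemented subspace of $X$;
\item $X$ is isometric to a subspace of $\ell_\infty(\lambda)$.
\end{enumerate}
\end{theorem}

By (i), every isomorph of $X$ is $82$-elastic. By (iii), $X$ does not contain $\ell_2(\lambda^+)$, whose points cannot be separated by $\lambda$ functionals. So, in contrast with \cite{AS}, this elastic space is not universal for its own density.

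The advantage of a singular cardinal is that the hypotheses of Theorem~\ref{square} are very hard to violate there \cite{Gi,St}.

\begin{theorem}[Gitik; Steel]\label{core}
Let $\lambda$ be a singular strong limit cardinal. If $2^\lambda>\lambda^+$, then there is an inner model with a measurable cardinal $\kappa$ of Mitchell order $\kappa^{++}$. If $\square_\lambda$ fails, then the axiom of determinacy holds in $L(\mathbb R)$.
\end{theorem}

The space $X$ is an increasing union of subspaces $X_\alpha$, $\alpha<\lambda^+$, of density at most $\lambda$. The main step (Proposition~\ref{rigid}) shows that, for large $\alpha$, a given renorming of $X$ is within distance about $3$ of $Z\oplus_\infty X/X_\alpha$, where $Z$ is a renorming of $X_\alpha$ and the quotient has its original norm. The quotient then absorbs $Z$, as in Pe\l czy\'nski's decomposition method \cite{P}.

There are two difficulties. First, $X$ must have so few independent directions that no renorming survives in all the quotients $X/X_\alpha$, and yet each $X_\alpha$ must be complemented. We obtain the projections from a system of extension operators, somewhat in the manner of Bourgain and Delbaen \cite{BD}. The rigidity is akin to that of the spaces of Shelah \cite{Sh} and Kunen (see \cite{N}) without uncountable biorthogonal systems. To get it we adapt an idea of Ostaszewski \cite{Os}: each requirement is guessed and met at a single stage, and is then inherited by all later stages.

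The second difficulty is to pass limit stages of uncountable cofinality, and to form in $X$ sums of uncountably many disjoint vectors. For this we build $X$ from weak$^*$ closed spaces of cardinality less than $\lambda$, arranged along coherent filtrations of the ordinals below $\lambda^+$.

The filtrations are described in Section~2 and the space is constructed in Section~3. Proposition~\ref{rigid} and Theorems~\ref{square} and~\ref{main} are proved in Section~4. Scalars are real.

\section{Coherent filtrations of $\lambda^+$}

From now on $\lambda$ is as in Theorem~\ref{square}, and $\lambda_0<\lambda_1<\cdots$ are infinite cardinals with supremum $\lambda$. The letters $\alpha,\beta,\gamma,\delta,\eta,\xi$ denote ordinals below $\lambda^+$, and $k,l,m,n$ denote nonnegative integers.

The principle $\square_\lambda$ of \cite{Je} asserts that there is a {\em square sequence}. This consists of a closed unbounded set $C_\alpha\subseteq\alpha$ of order type less than $\lambda$ for each limit $\alpha$, such that $C_\gamma=C_\alpha\cap\gamma$ whenever $\gamma\in\acc(C_\alpha)$. Here $\acc(C_\alpha)$ is the set of limit points of $C_\alpha$ below $\alpha$.

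Let $\mathcal H$ be the family of sets of hereditary cardinality at most $\lambda$. Since $|\mathcal H|=2^\lambda=\lambda^+$, the principle $\diamondsuit(S)$ for $S\subseteq\lambda^+$ can be stated as follows. There is a sequence $(F_\delta)_{\delta\in S}$ such that for each $F:\lambda^+\to\mathcal H$ the set $\{\delta\in S:F|_\delta=F_\delta\}$ is stationary. We use the following case of the main result of \cite{Z}.

\begin{theorem}[Zeman]\label{Zeman}
If $\lambda$ is singular, $2^\lambda=\lambda^+$ and $\square_\lambda$ holds, then $\diamondsuit(\{\delta<\lambda^+:\cf\delta=\cf\lambda\})$ holds.
\end{theorem}

The next lemma is a standard consequence.

\begin{lemma}\label{avoid}
There are a square sequence $(C_\alpha)$ and a set $S$ of ordinals of cofinality $\omega$ such that $\diamondsuit(S)$ holds and $S\cap\acc(C_\alpha)=\emptyset$ for all $\alpha$.
\end{lemma}

\begin{proof}
Take any square sequence, and let $(F_\delta)$ be given by Theorem~\ref{Zeman}. For $\eta<\lambda$ put $S_\eta=\{\delta:\cf\delta=\omega,\ \otp C_\delta=\eta\}$, and put $F^\eta_\delta(\gamma)=F_\delta(\gamma)(\eta)$ whenever this makes sense. Suppose that for each $\eta$ there are a function $F^\eta$ and a closed unbounded set $K_\eta$ with $F^\eta|_\delta\ne F^\eta_\delta$ for all $\delta\in K_\eta\cap S_\eta$. The function $F(\gamma)=(F^\eta(\gamma))_{\eta<\lambda}$ is guessed at some $\delta\in\bigcap_\eta K_\eta$, and $\eta=\otp C_\delta$ gives a contradiction. So $\diamondsuit(S_\eta)$ holds for some $\eta$.

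Let $S=S_\eta$. Whenever $\otp C_\alpha>\eta$, delete the first $\eta+1$ elements of $C_\alpha$. The result is a square sequence none of whose sets has a limit point in $S$ below its supremum.
\end{proof}

Fix $(C_\alpha)$ and $S$ as in the lemma, and a $\diamondsuit(S)$ sequence $(F_\delta)$. We shall choose sets $\Gamma_n(\alpha)$ with these properties.
\begin{enumerate}[label=($\Gamma$\arabic*)]
\item $\Gamma_0(\alpha)\subseteq\Gamma_1(\alpha)\subseteq\cdots$, $\ \bigcup_n\Gamma_n(\alpha)=\alpha$, and $|\Gamma_n(\alpha)|\le\lambda_n$.
\item $\Gamma_n(\alpha+1)=\Gamma_n(\alpha)\cup\{\alpha\}$. If $\gamma\in\Gamma_n(\alpha)$, then $\Gamma_n(\gamma)=\Gamma_n(\alpha)\cap\gamma$.
\item If $\alpha\notin S$ is a limit and $|C_\alpha|\le\lambda_n$, then $\acc(C_\alpha)\subseteq\Gamma_n(\alpha)$.
\end{enumerate}
Such systems are familiar as subadditive colorings or Jensen matrices \cite{T,FM}. We need to choose ours along with the Banach space, so we record the freedom that is available.

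A {\em ladder} for an ordinal $\delta$ of cofinality $\omega$ consists of ordinals $\gamma_0<\gamma_1<\cdots$ with supremum $\delta$ and integers $0=m_0<m_1<\cdots$ such that $\gamma_l\in\Gamma_{m_{l+1}}(\gamma_{l+1})$ for all $l$. It determines the sets
\begin{equation}\label{ladder}
\Gamma_n(\delta)=\Gamma_n(\gamma_l+1),\qquad m_l\le n<m_{l+1}.
\end{equation}

\begin{lemma}\label{filtration}
A system satisfying $(\Gamma1)$--$(\Gamma3)$ below $\alpha$ can be extended to $\alpha$. If $\alpha\in S$, this can be done by \eqref{ladder} with any ladder for $\alpha$.
\end{lemma}

\begin{proof}
Only limit $\alpha$ need attention. For any ladder, $(\Gamma2)$ gives $\Gamma_n(\gamma_l+1)\subseteq\Gamma_n(\gamma_{l+1})$ when $n\ge m_{l+1}$. It follows that the sets \eqref{ladder} satisfy $(\Gamma1)$ and $(\Gamma2)$. This settles the case $\alpha\in S$.

Let $\alpha\notin S$. If $\acc(C_\alpha)$ is bounded in $\alpha$, then $\cf\alpha=\omega$. Use a ladder, with $\gamma_0=\max\acc(C_\alpha)$ if this set is nonempty. In that case $\Gamma_n(\gamma_0+1)\subseteq\Gamma_n(\alpha)$ for all $n$, and $(\Gamma3)$ is inherited from $\gamma_0\notin S$.

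If $\acc(C_\alpha)$ is unbounded in $\alpha$, put $\Gamma_n(\alpha)=\emptyset$ when $|C_\alpha|>\lambda_n$, and otherwise put $\Gamma_n(\alpha)=\bigcup\{\Gamma_n(\gamma):\gamma\in\acc(C_\alpha)\}$. In the latter case $(\Gamma3)$ gives $\gamma\in\Gamma_n(\gamma')$ for $\gamma<\gamma'$ in $\acc(C_\alpha)$. So the sets in the union are initial segments of one another, and all three conditions follow.
\end{proof}

\section{Extension operators and the space $X$}

Let $I_k$ be the set of all functions from $\lambda_k^+$ to $\omega$. These sets are disjoint. Put $J_k=I_0\cup\dots\cup I_k$ and $I=\bigcup_kI_k$, so that $|J_k|=|I_k|<\lambda$ and $|I|=\lambda$. Fix a point $i_0\in I_0$.

A {\em box} in $I_k$ is a set obtained by prescribing the values of a function at no more than $\lambda_k$ points. Every box has cardinality $|I_k|$ and contains infinitely many disjoint boxes. The intersection of a chain of at most $\lambda_k$ boxes is a box. We single out the boxes
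$$R_k=\{i\in I_k:i(0)=0\},\qquad O_k=\{i\in I_k:i(0)=1\},$$
and put $R=\bigcup_kR_k$. The unit vectors of $\ell_\infty(I)$ are denoted by $e_i$, and $1_B$ is the indicator function of $B$.

Every Banach space of density at most $\lambda$ is isometric to a subspace $Z$ of $\ell_\infty(I)$ whose members are supported in $R$ and satisfy
\begin{equation}\label{tailnorm}
\|z\|=\lim_k\|1_{R_k}z\|.
\end{equation}
Indeed, take a $1$-norming family $(\varphi_\xi)_{\xi<\lambda}$ in the dual ball, and let the coordinates in $R_k$ list the $\varphi_\xi$ with $\xi<\lambda_k$. There are at most $2^\lambda=\lambda^+$ isometry types of such spaces. So we can fix subspaces $Z_\alpha$, $\alpha<\lambda^+$, of this form among which every type occurs unboundedly often.

Choose sets $U_{\alpha,n}\subseteq\ell_\infty(I)$, increasing with $n$, which consist of $1_R$, the vectors $e_i$ for $i\in J_n$, and at most $\lambda_n$ members of $Z_\alpha$. We require that $Z_\alpha\cap\bigcup_nU_{\alpha,n}$ be dense in $Z_\alpha$.

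We work in $\ell_\infty(\lambda^+\times I)$, with its weak$^*$ topology as the dual of $\ell_1(\lambda^+\times I)$. The {\em row} $\alpha$ of a vector $x$ is $x_\alpha=x(\alpha,\cdot)\in\ell_\infty(I)$. We write $x|\alpha$ for the vector obtained by replacing the rows $\ge\alpha$ by zero. Vectors are {\em disjoint} if their supports are.

Call $x$ {\em regular at} $\gamma$ if there is $z\in Z_\gamma$ such that $x_\gamma=z$ on $R_k$ for all large $k$. By \eqref{tailnorm} this $z$ is unique. We denote it by $\pi_\gamma x$, and note that $\|\pi_\gamma x\|\le\|x_\gamma\|$. A vector is {\em regular} if it is regular at every $\gamma$. The regular vectors form a linear space.

A {\em disjoint operator} is a map $T:\ell_\infty(I)\to\ell_\infty(\lambda^+\times I)$ of the form $Tu=\sum_iu(i)v_i$, where the $v_i$ are pairwise disjoint vectors of norm at most one. The sum converges weak$^*$. Such a $T$ is a weak$^*$ continuous contraction which preserves disjointness. A sum of disjoint operators with mutually disjoint ranges is a disjoint operator.

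By recursion on $\alpha$ we shall define the sets $\Gamma_n(\alpha)$, boxes $B_k(\alpha)\subseteq O_k$ for $k\ge1$, and a disjoint operator $L_\alpha$ whose values are supported in the rows below $\alpha$. Let $G_\alpha u$ be the vector which agrees with $L_\alpha u$ below row $\alpha$, has $u$ in row $\alpha$, and vanishes above it. Thus $G_\alpha$ is an isometric disjoint operator. Put
\begin{align*}
P_\alpha x&=x|\alpha-L_\alpha x_\alpha,\\
N_n(\alpha)&=\overline{\operatorname{span}}^{\,w^*}\{G_\gamma u:\gamma\in\Gamma_n(\alpha),\ u\in U_{\gamma,n}\},\\
H_n(\alpha)&=\{x: x\text{ is disjoint from }N_n(\alpha),\ P_\gamma x=0\text{ for all }\gamma\in\Gamma_n(\alpha)\}.
\end{align*}
The recursion will maintain the following conditions, for all $u\in\ell_\infty(I)$.
\begin{enumerate}[label=(L\arabic*)]
\item If $\gamma\in\Gamma_n(\alpha)$, then $P_\gamma L_\alpha u\in N_n(\gamma)$.
\item $L_\alpha u$ is regular.
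\item If $k\ge1$ and $i\in B_k(\alpha)$, then $G_\alpha e_i\in H_{k-1}(\alpha+1)$. Moreover, $i\in B_k(\gamma)$ and $(G_\alpha e_i)(\gamma,i)=1$ for every $\gamma\in\Gamma_{k-1}(\alpha+1)$.
\end{enumerate}

The operator $P_\alpha$ is weak$^*$ continuous and depends only on the rows $\le\alpha$. So $H_n(\alpha)$ is a weak$^*$ closed subspace. The space $N_n(\alpha)$ has a weak$^*$ dense subset of some cardinality $\mu<\lambda$. Since $\lambda$ is a strong limit,
\begin{equation}\label{small}
|N_n(\alpha)|\le2^{2^\mu}<\lambda.
\end{equation}
If $m\le n$ and $\Gamma_m(\alpha)\subseteq\Gamma_n(\beta)$, then $N_m(\alpha)\subseteq N_n(\beta)$ and $H_n(\beta)\subseteq H_m(\alpha)$. These inclusions will be used without comment, usually through the remark that $\alpha\in\Gamma_n(\beta)$ implies $\Gamma_n(\alpha+1)\subseteq\Gamma_n(\beta)$. In particular, the spaces $N_n(\alpha)$ form an upward directed family.

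The following facts hold as soon as the operators involved have been defined.

\begin{fact}\label{basic}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item If $\gamma\in\Gamma_n(\beta)$, then $P_\gamma N_n(\beta)\subseteq N_n(\gamma)$.
\item If $P_\gamma x=0$, then $x|(\gamma+1)=G_\gamma x_\gamma$, and $x$ is regular at every $\eta<\gamma$.
\item If $\gamma\in\Gamma_n(\beta)$ and $x\in H_n(\beta)$, then $x_\gamma$ vanishes on $J_n\cup R$.
\item If $\gamma\in\Gamma_n(\beta)$, $x\in N_n(\beta)$ and $k>n$, then $x_\gamma$ vanishes on the box $B_k(\beta)$, which is contained in $B_k(\gamma)$.
\end{enumerate}
\end{fact}

\begin{proof}
For (a) it suffices to consider $G_\alpha u$ with $\alpha\in\Gamma_n(\beta)$ and $u\in U_{\alpha,n}$. If $\alpha<\gamma$, this vector lies in $N_n(\gamma)$ and is fixed by $P_\gamma$. If $\alpha=\gamma$, it is annihilated by $P_\gamma$. If $\alpha>\gamma$, then $\gamma\in\Gamma_n(\alpha)$ and (L1) applies. Part (b) follows from the definition of $P_\gamma$ and (L2), and (c) from the choice of $U_{\gamma,n}$. For (d), let $i\in B_k(\beta)$. By (L3), $i\in B_k(\gamma)$, and $G_\beta e_i$ is nonzero at $(\gamma,i)$ and disjoint from $N_n(\beta)$.
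\end{proof}

The operator $L_\alpha$ will be a sum of pieces of two kinds. Those of the first kind copy row $\alpha$ into the earlier rows.

Suppose that the recursion has been carried out below $\alpha$ and that the sets $\Gamma_n(\alpha)$ have been chosen. Fix $k\ge1$ and write $\Gamma=\Gamma_{k-1}(\alpha)$. If $\Gamma$ is empty, put $A_{\alpha,k}=0$ and $B_k(\alpha)=O_k$. Otherwise the boxes $B_k(\gamma)$, $\gamma\in\Gamma$, decrease by (L3), so their intersection $B^*$ is a box. Let $B'\subseteq B^*$ be a box, to be specified later. Choose a box $B_k(\alpha)\subseteq B'$ with $|B'\setminus B_k(\alpha)|=|J_k|$, and an injection $\sigma:J_k\to B'$ which is the identity on $B_k(\alpha)$. Take an ultrafilter $\mathcal U$ on $\Gamma$ containing all nonempty final segments, and define
\begin{equation}\label{piece}
w_i=w^*\text{-}\lim_{\gamma\to\mathcal U}G_\gamma e_i\quad(i\in B'),\qquad
A_{\alpha,k}u=\sum_{i\in J_k}u(i)\,w_{\sigma(i)}.
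\end{equation}

\begin{lemma}\label{standard}
$A_{\alpha,k}$ is a disjoint operator whose values are regular and lie in $N_k(\alpha)\cap H_{k-1}(\alpha)$. If $\gamma\in\Gamma_{k-1}(\alpha)$ and $i\in J_k$, then $(A_{\alpha,k}e_i)(\gamma,\sigma(i))=1$.
\end{lemma}

\begin{proof}
We may assume $\Gamma\neq\emptyset$. For fixed $\gamma\in\Gamma$ the vectors $G_\gamma e_i$, $i\in B'$, are disjoint members of the unit ball of $N_k(\alpha)$. Hence so are the $w_i$.

Fix $\eta\in\Gamma$ and $i\in B'$. If $\eta\le\gamma\in\Gamma$, then $\eta\in\Gamma_{k-1}(\gamma+1)$. By (L3), $G_\gamma e_i$ is annihilated by $P_\eta$, is disjoint from $G_\eta u$ for $u\in U_{\eta,k-1}$, and equals $1$ at $(\eta,i)$. These properties pass to $w_i$. This proves everything except regularity.

Let $x=A_{\alpha,k}u$. If $\eta$ is smaller than some member of $\Gamma$, then $x$ is regular at $\eta$ by Fact~\ref{basic}(b). If $\eta\in\Gamma$, use Fact~\ref{basic}(c). For all other $\eta$ we have $x_\eta=0$.
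\end{proof}

The pieces of the second kind are supplied by the diamond sequence.

\begin{definition}
A disjoint operator $T$ is {\em $(\gamma,m)$-admissible} if
\begin{enumerate}
\item $Te_i=0$ for $i\notin J_m$;
\item the values of $T$ are regular and lie in $H_m(\gamma+1)$;
\item the range of $T$ is contained in some $N_n(\beta)$;
\item for each $k>m$ there is a box inside $B_k(\gamma)$ on which $(Tu)_\gamma$ vanishes for all $u$.
\end{enumerate}
It is {\em below $\delta$} if $\beta<\delta$ can be taken in (3).
\end{definition}

An admissible operator is coded by the nonzero entries of the vectors $Te_i$, and so may be regarded as a member of $\mathcal H$. For $\gamma<\delta$ and $\delta$ a limit, being $(\gamma,m)$-admissible and below $\delta$ depends only on the stages before $\delta$.

We can now describe stage $\alpha$. If $\alpha\notin S$, choose the sets $\Gamma_n(\alpha)$ by Lemma~\ref{filtration}, take $B'=B^*$ for each $k$, and put
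\begin{equation}\label{Lplain}
L_\alpha=\sum_{k\ge1}A_{\alpha,k}.
\end{equation}

Let $\alpha=\delta\in S$. If $F_\delta$ assigns to each $\gamma<\delta$ a sequence $(T_{\gamma,m})_m$, where $T_{\gamma,m}$ is $(\gamma,m)$-admissible and below $\delta$, we use these operators. Otherwise put $T_{\gamma,m}=0$ for all $\gamma,m$. Choose successively the terms of a ladder $(\gamma_l,m_l)$ for $\delta$ so that the range of $T_l=T_{\gamma_l,m_l}$ lies in $N_{m_{l+1}}(\gamma_{l+1})$. Define $\Gamma_n(\delta)$ by \eqref{ladder}. Then
\begin{equation}\label{Trange}
T_l\text{ takes its values in }H_{m_l}(\delta)\cap N_{m_{l+1}}(\delta).
\end{equation}
If $m_l<k\le m_{l+1}$, then $\gamma_l$ is the largest member of $\Gamma_{k-1}(\delta)$. So in \eqref{piece} we have $B^*=B_k(\gamma_l)$ and $w_i=G_{\gamma_l}e_i$. Take for $B'$ a box given by condition (4) for $T_l$, and put
\begin{equation}\label{Lguess}
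L_\delta=\sum_{k\ge1}A_{\delta,k}+\sum_{l\ge0}T_l.
\end{equation}
The summands in \eqref{Lplain} and \eqref{Lguess} are the {\em pieces} of $L_\alpha$.

\begin{lemma}\label{stage}
The pieces of $L_\alpha$ have mutually disjoint ranges, and $L_\alpha$ satisfies {\rm(L1)--(L3)}.
\end{lemma}

\begin{proof}
Since $N_n(\alpha)$ and $H_n(\alpha)$ are disjoint, Lemma~\ref{standard} and \eqref{Trange} give the first assertion, except for a pair $A_{\alpha,k}$, $T_l$ with $m_l<k\le m_{l+1}$. In that case the values of $A_{\alpha,k}$ have the form $G_{\gamma_l}v$ with $v$ supported in $B'$. On the other hand, $(T_lu)|(\gamma_l+1)=G_{\gamma_l}(T_lu)_{\gamma_l}$ by Fact~\ref{basic}(b), and $(T_lu)_{\gamma_l}$ vanishes on $B'$. So these ranges are disjoint as well.

Let $\gamma\in\Gamma_n(\alpha)$. All but finitely many pieces take their values in $H_n(\alpha)$. These values vanish on $\{\gamma\}\times R$, and the values of the remaining pieces are regular. This proves (L2).

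For (L1), the pieces with values in $H_n(\alpha)$ are annihilated by $P_\gamma$, and those with values in $N_n(\alpha)$ are covered by Fact~\ref{basic}(a). The only other possible piece is $T_l$ with $m_l<n<m_{l+1}$. By \eqref{ladder}, either $\gamma=\gamma_l$ or $\gamma\in\Gamma_n(\gamma_l)$. In the first case $P_\gamma T_lu=0$. In the second,
$$P_\gamma T_lu=P_\gamma L_{\gamma_l}(T_lu)_{\gamma_l}\in N_n(\gamma)$$
by (L1) at stage $\gamma_l$.

For (L3), let $i\in B_k(\alpha)$. A piece which does not annihilate $e_i$ is either $A_{\alpha,k'}$ with $k'\ge k$ or $T_l$ with $m_l\ge k$. Hence $L_\alpha e_i\in H_{k-1}(\alpha)$, and so $G_\alpha e_i\in H_{k-1}(\alpha)$. Also $P_\alpha G_\alpha=0$. Every $u\in U_{\alpha,k-1}$ vanishes at $i$, so $G_\alpha u$ is disjoint from $G_\alpha e_i$. Thus $G_\alpha e_i\in H_{k-1}(\alpha+1)$. The rest of (L3) follows from Lemma~\ref{standard}, because $B_k(\alpha)\subseteq B^*$ and $\sigma(i)=i$.
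\end{proof}

This completes the recursion. Let $X^0$ be the linear space of regular vectors in $\bigcup_{n,\beta}N_n(\beta)$, and let $X$ be its norm closure. Let $X_\alpha$ consist of the members of $X$ supported in the rows below $\alpha$.

\begin{proposition}\label{space}
The space $X$ has density $\lambda^+$, and for each $\alpha$ the following hold.
\begin{enumerate}[label=(\alph*)]
\item $P_\alpha$ projects $X$ onto $X_\alpha$ and maps $X^0$ into $X^0\cap\bigcup_nN_n(\alpha)$. The density of $X_\alpha$ is at most $\lambda$.
\item For $x\in X$ we have $\|x_\alpha\|=\sup_{\beta\ge\alpha}\|x_\beta\|=\operatorname{dist}(x,X_\alpha)$.
\item For each Banach space $V$ of density at most $\lambda$ there are contractions $j:V\to X/X_\alpha$ and $\pi:X/X_\alpha\to V$ such that $\pi j$ is the identity.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) follows from Fact~\ref{basic}(a), (L2) and \eqref{small}. The vectors $G_\alpha e_{i_0}$ belong to $X^0$ and are $1$-separated, while $|X^0|\le\lambda^+$. So $X$ has density $\lambda^+$.

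For (b), let $x\in X^0$, $\alpha<\beta$ and $i\in I$. Choose $k$ so large that $i\in J_k$, $\alpha\in\Gamma_{k-1}(\beta)$ and $P_\beta x\in N_{k-1}(\beta)$. Since $x|\beta=P_\beta x+L_\beta x_\beta$, the vector $x$ agrees with $x(\beta,i)A_{\beta,k}e_i$ on the support of $A_{\beta,k}e_i$. By Lemma~\ref{standard}, $x(\beta,i)$ is therefore an entry of $x_\alpha$. This gives the first equality on $X^0$, and hence on $X$. The vector $x-P_\alpha x$ agrees with $L_\alpha x_\alpha$ below row $\alpha$ and with $x$ elsewhere, so its norm is $\|x_\alpha\|$. The second equality follows.

For (c), choose $\gamma\ge\alpha$ with $Z_\gamma$ isometric to $V$. By (L2), $G_\gamma$ maps a dense subset of $Z_\gamma$ into $X^0$, so it maps $Z_\gamma$ into $X$. Put $jz=G_\gamma z+X_\alpha$. Since $\|\pi_\gamma x\|\le\|x_\gamma\|\le\|x_\alpha\|$ on $X^0$, the map $\pi_\gamma$ induces the required $\pi$.
\end{proof}

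The projections $P_\alpha$ may have large norm after $X$ is renormed. We correct this by removing finitely many pieces. For a successor ordinal $\alpha$ put
$$E_{\alpha,m}x=x-P_\alpha x-\sum_{k=1}^mA_{\alpha,k}x_\alpha.$$

\begin{lemma}\label{lift}
Let $\alpha$ be a successor and $E=E_{\alpha,m}$.
\begin{enumerate}[label=(\alph*)]
\item $E$ is a projection on $X$ with kernel $X_\alpha$, and $\|Ex\|=\|x_\alpha\|$ for $x\in X$.
\item If $x\in X^0$, then $Ex\in X^0\cap H_m(\alpha)$ and $x-Ex\in X^0\cap\bigcup_nN_n(\alpha)$.
\item If $n\ge m$ and $\alpha\in\Gamma_n(\beta)$, then $E$ maps $N_n(\beta)$ into itself and is the identity on $H_n(\beta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{Lplain}, $Ex$ agrees with $\sum_{k>m}A_{\alpha,k}x_\alpha$ below row $\alpha$ and with $x$ elsewhere. Parts (a) and (b) now follow from Lemma~\ref{standard} and Proposition~\ref{space}. The first assertion of (c) follows from Fact~\ref{basic}(a) and Lemma~\ref{standard}. If $x\in H_n(\beta)$, then $P_\alpha x=0$ and $x_\alpha$ vanishes on $J_m$, so $Ex=x$.
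\end{proof}

The diamond sequence will be used only through the next lemma.

\begin{lemma}\label{catch}
Suppose that a $(\gamma,m)$-admissible operator $T_{\gamma,m}$ is given for every $\gamma<\lambda^+$ and every $m$. Then for unboundedly many $\delta$ there is a ladder $(\gamma_l,m_l)$ for $\delta$ such that the operators $T_l=T_{\gamma_l,m_l}$ have the following property. If $x\in X^0$, then for all sufficiently large $l$ and all $i\in I$,
\begin{equation}\label{copy}
x=x(\delta,i)\,T_le_i\quad\text{on the support of }T_le_i.
\end{equation}
\end{lemma}

\begin{proof}
For a closed unbounded set of $\delta$, all the $T_{\gamma,m}$ with $\gamma<\delta$ are below $\delta$. For stationarily many such $\delta\in S$, the function $\gamma\mapsto(T_{\gamma,m})_m$ restricts to $F_\delta$. Take the ladder used at such a stage. Given $x\in X^0$, choose $n$ with $P_\delta x\in N_n(\delta)$. If $m_l\ge n$, then $P_\delta x$ is disjoint from the range of $T_l$ by \eqref{Trange}. Now \eqref{copy} follows from $x|\delta=P_\delta x+L_\delta x_\delta$ and Lemma~\ref{stage}.
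\end{proof}

\section{Equivalent norms on $X$}

We first produce admissible operators which pass through a prescribed unbounded set of coordinates. This is the step which requires uncountable sums in $X$.

\begin{lemma}\label{sums}
Let $\Delta\subseteq\lambda^+$ be unbounded, and let $\gamma$ and $m$ be given. There is a $(\gamma,m)$-admissible operator $T$ such that for each $i\in J_m$ there are $\delta_+,\delta_-\in\Delta$ with $(Te_i)(\delta_\pm,i_0)=\pm1$.
\end{lemma}

\begin{proof}
For $\nu<\lambda$ choose successor ordinals $\xi_\nu$ and points $\delta_\nu\in\Delta$ so that $\gamma<\xi_\nu\le\delta_\nu<\xi_{\nu'}$ whenever $\nu<\nu'$. Let $\beta$ exceed all of them. The sets $\{\nu:\xi_\nu,\delta_\nu\in\Gamma_n(\beta)\}$ increase to $\lambda$. So there are $n\ge m$ and a set $\Lambda\subseteq\lambda$ of cardinality $|J_m|$ such that $\Gamma_n(\beta)$ contains $\gamma$ and all $\xi_\nu,\delta_\nu$ with $\nu\in\Lambda$. For $\nu\in\Lambda$ put
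$$y_\nu=E_{\xi_\nu,n}G_{\delta_\nu}e_{i_0}.$$
By Lemma~\ref{lift}, $y_\nu\in X^0\cap N_n(\beta)\cap H_n(\xi_\nu)$. It has norm one, equals $1$ at $(\delta_\nu,i_0)$, and vanishes in the rows above $\delta_\nu$.

Let $\nu<\nu'$ belong to $\Lambda$. By Fact~\ref{basic}(a), $y_\nu=P_{\xi_{\nu'}}y_\nu\in N_n(\xi_{\nu'})$, so $y_\nu$ and $y_{\nu'}$ are disjoint. Also $\xi_\nu\in\Gamma_n(\xi_{\nu'})$, so
\begin{equation}\label{kill}
P_{\xi_\nu}y_{\nu'}=0.
\end{equation}
Split $\Lambda$ into pairs $\{\nu_+(i),\nu_-(i)\}$, $i\in J_m$. Define a disjoint operator by $Te_i=y_{\nu_+(i)}-y_{\nu_-(i)}$ for $i\in J_m$, and $Te_i=0$ otherwise. We check that $T$ is admissible.

Let $y=\sum_{\nu\in\Lambda}a_\nu y_\nu$ with $(a_\nu)$ bounded. Since $\gamma\in\Gamma_n(\xi_\nu)$, each $y_\nu$ lies in the weak$^*$ closed space $N_n(\beta)\cap H_m(\gamma+1)$, and hence so does $y$. By Fact~\ref{basic}(c) and (d), $y_\gamma$ vanishes on $J_n$ and on $B_k(\beta)$ for $k>n$. This gives condition (4).

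It remains to see that $y$ is regular at each $\eta$. Among the $y_\nu$ with $\xi_\nu\le\eta$, at most one is nonzero in row $\eta$. If there are other indices, let $\nu_0$ be the least of them. The vector $y_{\nu_0}$ is regular, and $\sum_{\nu>\nu_0}a_\nu y_\nu$ is regular at $\eta$ by \eqref{kill} and Fact~\ref{basic}(b). So $y$ is regular at $\eta$.
\end{proof}

\begin{proposition}\label{rigid}
Let $|\cdot|$ be an equivalent norm on $X$ and let $a>1$. There is $c>0$ such that for every sufficiently large successor ordinal $\alpha$ there is $m$ with
$$c\|x_\alpha\|\le a|x|\quad\text{and}\quad|E_{\alpha,m}x|\le ac\|x_\alpha\|\qquad(x\in X).$$
\end{proposition}

\begin{proof}
Put
$$c(\alpha,m)=\sup\{|y|:y\in X^0\cap H_m(\alpha),\ \|y\|\le1\},\qquad c=\inf_{\alpha,m}c(\alpha,m).$$
If $i\in B_{m+1}(\alpha)$, then $G_\alpha e_i$ is a unit vector in $X^0\cap H_m(\alpha)$. So $c>0$, and after scaling $|\cdot|$ we may assume that $c=1$. Fix $M$ with $\|x\|\le M|x|$ on $X$, and $0<\epsilon<1$ such that $1+\epsilon\le a$ and $1+3\epsilon M\le a$. Let $\mathcal B$ be the unit ball of $(X,|\cdot|)^*$.

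Choose $\alpha_*$ and $m_*$ with $c(\alpha_*,m_*)<1+\epsilon$. Replacing $\alpha_*$ by $\alpha_*+1$, we may assume that it is a successor. Write $E=E_{\alpha_*,m_*}$. By Lemma~\ref{lift},
\begin{equation}\label{upper}
|f(Ex)|\le(1+\epsilon)\|x\|\qquad(f\in\mathcal B,\ x\in X).
\end{equation}
Given a successor $\alpha>\alpha_*$, take $m\ge m_*$ with $\alpha_*\in\Gamma_m(\alpha)$. Then $E_{\alpha,m}$ maps $X^0$ into $X^0\cap H_{m_*}(\alpha_*)$, and the second inequality of the proposition follows. To prove the first we apply Lemma~\ref{catch} twice.

\medskip\noindent{\em Step 1. For all $\gamma$ and $m$ there are $f\in\mathcal B$ and $y\in X^0$ such that $f(Ey)>1-\epsilon$ and the operator $u\mapsto u(i_0)y$ is $(\gamma,m)$-admissible.}

Choose $\beta'$ and $m'\ge\max(m,m_*)$ with $\gamma,\alpha_*\in\Gamma_{m'}(\beta')$. Since $c(\beta',m')\ge1$, there are $v\in X^0\cap H_{m'}(\beta')$ and $f\in\mathcal B$ with $\|v\|\le1$ and $f(v)>1-\epsilon$. Then $v\in H_m(\gamma+1)$, and $Ev=v$ by Lemma~\ref{lift}(c). Choose $\beta$ and $n\ge m$ with $v\in N_n(\beta)$ and $\gamma\in\Gamma_n(\beta)$.

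For $m<k\le n$ and a box $B\subseteq B_k(\gamma)$, put $v^B=G_\gamma(1_Bv_\gamma)$. By (L2) and (L3), $v^B\in X^0\cap N_n(\beta)\cap H_m(\gamma+1)$. By Fact~\ref{basic}(b), $v^B$ is the restriction of $v$ to a set of coordinates, and disjoint boxes give disjoint vectors. So the numbers $|f(Ev^B)|$ are summable over any disjoint sequence of such boxes. We can therefore choose boxes $B'_k\subseteq B_k(\gamma)$ so that
$$y=v-\sum_{m<k\le n}v^{B'_k}$$
still satisfies $f(Ey)>1-\epsilon$. This $y$ lies in the unit ball of $X^0\cap N_n(\beta)\cap H_m(\gamma+1)$. Its row $\gamma$ vanishes on $B'_k$ for $m<k\le n$, and on $B_k(\beta)$ for $k>n$ by Fact~\ref{basic}(d). This completes Step 1.

\medskip\noindent{\em Step 2. There are an unbounded set $\Delta\subseteq\lambda^+$ and functionals $f^\delta\in\mathcal B$, $\delta\in\Delta$, such that}
\begin{equation}\label{coordinate}
|f^\delta(Ex)-x(\delta,i_0)|\le3\epsilon\|x\|\qquad(x\in X).
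\end{equation}

Apply Lemma~\ref{catch} to the operators from Step 1, and let $\Delta$ be the resulting unbounded set. Fix $\delta\in\Delta$. Let $f_l$ and $y_l$ be the functional and the vector belonging to $(\gamma_l,m_l)$, and put $t_l=f_l\circ E$. By \eqref{upper}, $\|t_l\|\le1+\epsilon$ and $|t_l(y_l)-1|\le\epsilon$.

Let $x\in X^0$ with $\|x\|\le1$. By \eqref{copy}, for large $l$ the vector $z_l=x-x(\delta,i_0)y_l$ is the restriction of $x$ to the complement of the support of $y_l$. Thus $\|y_l\pm z_l\|\le1$, and
$$|t_l(z_l)|\le\|t_l\|-t_l(y_l)\le2\epsilon.$$
Consequently $|t_l(x)-x(\delta,i_0)|\le3\epsilon$ for large $l$. Any weak$^*$ cluster point $f^\delta$ of $(f_l)$ in $\mathcal B$ satisfies \eqref{coordinate}.

\medskip\noindent{\em Step 3. There is $\eta$ such that $\|x_\eta\|\le a|x|$ for all $x\in X$.}

By \eqref{small}, and because $\lambda$ is a strong limit, there are fewer than $\lambda$ real functions on $X^0\cap N_m(\alpha_*)$. So for each $m$ there is an unbounded set $\Delta_m\subseteq\Delta$ such that all $f^\delta$, $\delta\in\Delta_m$, agree on $X^0\cap N_m(\alpha_*)$. Let $T_{\gamma,m}$ be given by Lemma~\ref{sums} for the set $\Delta_m$. Apply Lemma~\ref{catch} to these operators, obtaining an ordinal $\eta$ and a ladder $(\gamma_l,m_l)$ for $\eta$.

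Let $x\in X^0$ and $i\in I$. Choose $l$ so large that \eqref{copy} holds with $\eta$ in place of $\delta$, that $i\in J_{m_l}$, and that $x-Ex\in N_{m_l}(\alpha_*)$. By the choice of $T_l$ there are $\delta_+,\delta_-\in\Delta_{m_l}$ with
$$x(\delta_\pm,i_0)=\pm x(\eta,i).$$
The functional $f=\frac12(f^{\delta_+}-f^{\delta_-})$ belongs to $\mathcal B$ and annihilates $x-Ex$. Hence \eqref{coordinate} gives $|f(x)-x(\eta,i)|\le3\epsilon\|x\|$, and
$$|x(\eta,i)|\le|x|+3\epsilon\|x\|\le(1+3\epsilon M)|x|\le a|x|.$$
As $X^0$ is dense in $X$, this completes Step 3.

\medskip
For $\alpha\ge\eta$ we have $\|x_\alpha\|\le\|x_\eta\|$ by Proposition~\ref{space}(b), and the first inequality follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{square}]
Assertions (ii) and (iii) are the case $\alpha=0$ of Proposition~\ref{space}(c) and (b). For (i), let $|\cdot|_1$ and $|\cdot|_2$ be equivalent norms on $X$, and let $a>1$. Scale the norms so that Proposition~\ref{rigid} holds for both with $c=1$, and choose a successor $\alpha$ which is large enough for both. Let $Y=X/X_\alpha$ with the quotient of the original norm, and let $W_s=(X_\alpha,|\cdot|_s)$ for $s=1,2$.

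Fix $s$, and let $E=E_{\alpha,m}$ be the projection provided for $|\cdot|_s$. The map
$$\Phi_s:(X,|\cdot|_s)\to W_s\oplus_\infty Y,\qquad\Phi_sx=\bigl(\tfrac12(x-Ex),\,x+X_\alpha\bigr),$$
is a linear bijection. Since $\|x_\alpha\|\le a|x|_s$ and $|Ex|_s\le a^2|x|_s$, we have $\|\Phi_s\|\le a^2$. Since $|x|_s\le|x-Ex|_s+a\|x_\alpha\|$, we have $\|\Phi_s^{-1}\|\le2+a$.

Let $V$ be the $c_0$-sum of countably many copies of $W_1\oplus_\infty W_2$. It has density at most $\lambda$, and there is a surjective isometry $\tau:W_1\oplus_\infty V\to W_2\oplus_\infty V$. Take $j$ and $\pi$ from Proposition~\ref{space}(c), and define $\Psi:W_1\oplus_\infty Y\to W_2\oplus_\infty Y$ by
$$\Psi(w,y)=(w',\,y-j\pi y+jv'),\qquad\text{where }(w',v')=\tau(w,\pi y).$$
Then $\|\Psi\|\le3$. Because $\pi(y-j\pi y+jv')=v'$, the same formula with $\tau^{-1}$ in place of $\tau$ defines the inverse of $\Psi$, and so $\|\Psi^{-1}\|\le3$. The isomorphism $\Phi_2^{-1}\Psi\Phi_1$ shows that
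$$d\bigl((X,|\cdot|_1),(X,|\cdot|_2)\bigr)\le9a^4(2+a)^2.$$
Letting $a$ decrease to $1$ gives $D(X)\le81$.
\end{proof}

Theorem~\ref{main} now follows from Theorem~\ref{core}.

\begin{proof}[Proof of Theorem~\ref{main}]
Given a Banach space, choose an uncountable strong limit cardinal $\lambda$ of countable cofinality which exceeds its density. By a theorem of Solovay, determinacy makes $\omega_1$ measurable, so determinacy in $L(\mathbb R)$ yields an inner model with a measurable cardinal. Thus our hypothesis excludes both conclusions of Theorem~\ref{core}. Hence $2^\lambda=\lambda^+$ and $\square_\lambda$ hold, and Theorem~\ref{square} provides the required space $X$.
\end{proof}

\end{document}
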